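\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\seed}{\mathsf{s}}
\newcommand{\Xo}{X^\circ}
\newcommand{\Xc}{\check{X}}
\newcommand{\WR}{W_{\mathrm{Rie}}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{Disk potential functions for flag manifolds}
\author{Claude}
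\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the disk potential of the monotone Gelfand--Zeitlin torus in every orthogonal partial flag manifold. For every flag manifold $G/P$ of any Lie type and every seed of its cluster structure, we also prove that the disk potential of the associated monotone torus is Rietsch's superpotential in the dual cluster chart.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The disk potential of a monotone Lagrangian torus is the Laurent polynomial that counts its holomorphic disks of Maslov index two. Its critical points detect Floer cohomology, and it is expected to be the superpotential of the mirror in one torus chart \cite{Aur,FOOO}. For a toric Fano manifold it has one monomial for each facet of the moment polytope \cite{CO}. Nishinou, Nohara and Ueda \cite{NNU} extended this rule to toric degenerations whose central fiber has a small resolution. Their result covers the Gelfand--Zeitlin (GZ) systems of type A, and it applies to certain other string polytopes of that type \cite{CKLP}.

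Without a small resolution, further monomials can appear. There are general results on the Newton polytope and on the coefficients at its vertices \cite{GM,BGM,CKKP}, but they leave the other coefficients open. Kim \cite{Kim21} found these coefficients for the GZ tori in quadrics and in $\mathrm{OG}(2,\C^5)$ by comparing critical values with the spectrum of quantum cohomology. Polygon spaces were then treated in \cite{KLZ}. Among the cases that \cite{Kim21} leaves open are the GZ systems of the other isotropic flag manifolds and the systems attached to string polytopes. The latter belong to a larger family, with one torus for each seed of a cluster algebra. The disk potentials of these tori are conjectured to be the restrictions of a single mirror superpotential to the dual cluster charts; see \cite[Section 1.1]{CKKP}, and \cite{Cas} for Grassmannians. For flag manifolds and basic affine spaces of type A, this has been verified for a distinguished class of seeds \cite{CKLP,Kim26}.

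This paper solves both problems. For GZ tori, we confine the disks in each relevant class to a Liouville subdomain and count them there. For the torus of a seed, we keep the complex structure of $G/P$ and adapt the K\"ahler form to the torus, using holomorphic convexity. Wall-crossing then shows that the disk potential is a regular function on Rietsch's mirror, and the argument principle bounds its poles at infinity. These conditions place each part of the potential in a one-dimensional space.

\begin{thmA}[Theorem~\ref{thm_A}]
Let $X$ be any partial flag manifold of $\SO(N)$ with its monotone form, and let $\mathbf u_0$ be the center of its GZ polytope. The disk potential of the GZ fiber over $\mathbf u_0$ is $\sum z^v$, where the sum runs over all interlacing inequalities that take the form $\langle v,\mathbf u-\mathbf u_0\rangle\ge -1$ with $v\neq0$, counted with multiplicity.
\end{thmA}

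\begin{thmB}[Theorem~\ref{thm_B}]
Let $G$ be a complex simple group and $P$ a proper parabolic subgroup. Each seed $\seed$ of the cluster structure on $G/P$ determines a monotone Lagrangian torus $L_\seed\subset G/P$. Its disk potential is Rietsch's superpotential, with all quantum parameters equal to one, written in the cluster chart dual to $\seed$.
\end{thmB}

\begin{remark}\hfill
\begin{itemize}
\item The main theorem of \cite{Kim21} is the case of Theorem A in which $X$ is a quadric. We use that case once, to evaluate a local count that does not depend on $X$.
\item For the seed of a reduced word, Theorem B gives a closed formula \eqref{eq_rietsch} in terms of generalized minors. It is also the disk potential of the monotone torus obtained from the string degeneration (Proposition~\ref{prop_degeneration}).
\end{itemize}
\end{remark}

\section{Preliminaries on flag manifolds}

Throughout, $X$ is a flag manifold of complex dimension $n$, and every K\"ahler form on $X$ lies in the class $c_1(X)$. Any two such forms are symplectomorphic by Moser's theorem.

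\subsection{Gelfand--Zeitlin systems on orthogonal flag manifolds}\label{sec_GZ}

Fix $N\ge3$ and integers $0=p_0<p_1<\dots<p_s=r\le N/2$. We call the intervals $(p_{a-1},p_a]$ \emph{blocks}, and we set
\[
\lambda_i=N-1-p_{a-1}-p_a\quad (p_{a-1}<i\le p_a),\qquad \lambda_i=0\quad (r<i\le N/2).
\]
We assume $\lambda_r>0$; otherwise the last block can be dropped without changing $\lambda$. Let $X$ be the $\SO(N)$-orbit of the skew-symmetric matrix with diagonal blocks $\left(\begin{smallmatrix}0&\lambda_i\\-\lambda_i&0\end{smallmatrix}\right)$. Up to conjugation by $\mathrm O(N)$, these are all the monotone coadjoint orbits of $\SO(N)$.

For $A\in X$, the leading $j\times j$ submatrix $A^{(j)}$ is $\SO(j)$-conjugate to a block diagonal matrix with entries $u_{j,1}\ge u_{j,2}\ge\cdots$. Only $u_{2k,k}$ can be negative, and $|u_{2k,k}|\le u_{2k,k-1}$. Whenever the positions involved exist, the \emph{interlacing inequalities} hold:
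\begin{equation}\label{eq_interlace}
\begin{aligned}
u_{j+1,i}&\ge u_{j,i}, & u_{j,i}&\ge u_{j+1,i+1},\\
u_{2k+1,k}&\ge -u_{2k,k}, & u_{2k+1,k}&\ge -u_{2k+2,k+1}.
\end{aligned}
\end{equation}
A position $(j,i)$ is \emph{pinned} if $i>r$, or if $i$ and $i+N-j$ lie in one block. In that case $u_{j,i}\equiv\lambda_i$. The other positions are \emph{free}.

We recall some facts from \cite{GS,CK}. There are $n$ free positions. Their functions form the GZ system $\Phi\colon X\to\R^n$, which has connected fibers, and its image is the polytope $\Delta$ defined by \eqref{eq_interlace}. Call a free position $(j,i)$ \emph{isolated} at $A$ if $|u_{j,i}|$ differs from all other $|u_{j,i'}|$, and is nonzero when $j$ is odd. Near such a point $u_{j,i}$ is smooth and generates a circle action, namely conjugation by the rotations of the corresponding invariant plane of $A^{(j)}$. These actions commute. We write $\vartheta_p$ for the orbit, and for the angle, of the position $p$.

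The fibers can be described column by column. Suppose $A^{(j+1)}$ is obtained from $A^{(j)}$ by adding the column $\xi\in\R^j$. For $\varrho\ge0$, let $\xi_\varrho$ be the component of $\xi$ in the kernel of $(A^{(j)})^2+\varrho^2$. Then
\begin{equation}\label{eq_charpoly}
\det(\zeta-A^{(j+1)})=\det(\zeta-A^{(j)})\Big(\zeta+\sum_\varrho\frac{\zeta\,|\xi_\varrho|^2}{\zeta^2+\varrho^2}\Big).
\end{equation}
So rows $j$ and $j+1$ of the pattern $(u_{j,i})$ determine the lengths $|\xi_\varrho|$, and $\xi_\varrho\ne0$ exactly when the multiplicity of the eigenvalue $\sqrt{-1}\varrho$ drops. If $\ker A^{(j)}$ is a line, the Pfaffian also determines the sign of $\xi_0$. Over the interior of $\Delta$, one angle remains for each free position, so the fibers there are free $T^n$-orbits.

The \emph{center} $\mathbf u_0$ is the point with $u_{j,i}=j-2i$ at every free position. Substitute the pinned values into \eqref{eq_interlace}. An inequality that involves a free position then reads $\langle v,\mathbf u-\mathbf u_0\rangle\ge-d$ with $v\in\Z^n\setminus\{0\}$. We call it \emph{basic} if $d=1$, and we let $\cV$ be the multiset of the vectors $v$ of the basic inequalities.

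\begin{lemma}\label{lem_polytope}\hfill
\begin{enumerate}
\item The basic inequalities define $\Delta$.
\item The nonzero lattice points of $\operatorname{conv}\cV$ are its vertices, each of which occurs once in $\cV$, and the unit vectors $e_b$ of the free positions $b=(2k+1,k)$. The vector $e_b$ occurs twice in $\cV$ if $k=r$, and does not occur if $k<r$.
\item Away from the faces of codimension at least two, all free positions are isolated, so that $\Phi$ is a toric moment map there.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every inequality between two free positions is basic. The pinned positions of the $a$-th block form a triangle with corner $(N+1-p_a+p_{a-1},\,p_{a-1}+1)$. Those with $i>r$ form a region with corner $(2r+2,r+1)$. The value at a corner $(j,i)$ is $j-2i$, so an inequality between a corner and a free position is basic. Any other inequality between a pinned and a free position is a sum of two or more basic ones, which follow the border of the pinned region to its corner.

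(2) The elements of $\cV$ have the forms $\pm e_p$, $e_p-e_q$ and $e_b+e_c$, where $b=(2k+1,k)$ and $c$ is $(2k,k)$ or $(2k+2,k+1)$. A nonzero lattice point $v$ of $\operatorname{conv}\cV$ has a coordinate $v_p=\epsilon=\pm1$. It is therefore a convex combination of elements of $\cV$ of the forms $\epsilon e_p$ and $\epsilon e_p\pm e_q$. Hence $v$ is a vertex, unless $v=\epsilon e_p$ and both $\epsilon e_p\pm e_q$ lie in $\cV$ for some $q$. This happens exactly when $v=e_b$. If $b$ is free, then $(2k,k)$ is free, and $(2k+2,k+1)$ is free for $k<r$ and pinned to zero for $k=r$. In the last case the inequalities $u_b\ge\pm0$ both give $e_b$. No other vector is repeated.

(3) Suppose $u_{j,i}=|u_{j,i+1}|$ and one of these positions is free. Then $(j-1,i)$ is free, and $u_{j,i}=u_{j-1,i}=|u_{j,i+1}|$ gives two independent equalities in \eqref{eq_interlace}. Likewise, $u_{2k+1,k}=0$ forces $u_{2k,k}=0$.
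\end{proof}

\subsection{Lusztig charts}\label{sec_lusztig}

Now let $X=G/P$ with $G$ simple and simply connected. Let $I$ index the simple roots, let $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$, and let $I^P$ index the simple roots outside the Levi subgroup of $P$. Define $i^*$ by $\alpha_{i^*}=-w_0\alpha_i$. We write $U^\pm$ for the maximal unipotent subgroups, with $U^+\subset B\subset P$, and $E_i,F_i\colon\C\to U^\pm$ for the simple root subgroups. The lifts $\bar s_i$ are normalized by
\begin{equation}\label{eq_sl2}
F_i(t)=E_i(1/t)\,\bar s_i\,\alpha_i^\vee(t)\,E_i(1/t).
\end{equation}
They define a lift $\bar u$ of each Weyl group element $u$. Let $v_\omega$ be a highest weight vector of weight $\omega$, and let $p_{u\omega}(g)$ be the coefficient of $\bar uv_\omega$ in $gv_\omega$.

Let $w=w_0w_P$ be the longest minimal coset representative, and fix a reduced word $(i_1,\dots,i_n)$ for it. Put $w_k=s_{i_1}\cdots s_{i_k}$. We use the following positions in the word.
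\begin{itemize}
\item $k^-$ and $k^+$ are the previous and next positions with the letter $i_k$. We call $k$ \emph{mutable} if $k^+$ exists, and \emph{frozen} otherwise.
\item $\underline k_i$ and $\overline k_i$ are the first and last positions with the letter $i$.
\item For $j\in I^P$, deleting position $k(j)$ gives a reduced word for $ws_j$, and deleting position $l(j)$ gives one for $s_{j^*}w$.
\end{itemize}

The material of this subsection is a form of the Chamber Ansatz \cite{BZ,BFZ}. We give proofs in order to fix conventions. Set
\[
g_k=E_{i_1}(c_1)\bar s_{i_1}\cdots E_{i_k}(c_k)\bar s_{i_k},\qquad x_k=p_{\omega_{i_k}}(g_k).
\]
The map $c\mapsto g_nP$ identifies $\C^n$ with the open cell $BwP/P$. The complement of this cell consists of the Schubert divisors $D^j=\operatorname{div}p_{w\omega_j}$ for $j\in I^P$. With $x_{k^-}=1$ when $k^-$ does not exist, we have
\begin{equation}\label{eq_triangular}
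x_k=c_k\,x_{k^-}+(\text{a polynomial in }c_1,\dots,c_{k-1}).
\end{equation}
The zero set of $x_k$ is the product of an affine space with the part of a Richardson variety that lies in $Bw_kB/B$. So these zero sets are irreducible, and by \eqref{eq_triangular} they are distinct. Let $D_i$ be the closure of $\{x_{\overline k_i}=0\}$, and put
\[
D=\sum_{i\in I}D_i+\sum_{j\in I^P}D^j,\qquad \Xo=X\setminus D.
\]
On $\Xo$ we have $g_n\in U^-B$, which defines a regular map $\gamma\colon\Xo\to U^-$.

The \emph{Lusztig chart} is $t\mapsto F(t)P$, where $F(t)=F_{i_1}(t_1)\cdots F_{i_n}(t_n)$ and $t\in(\C^*)^n$. On this chart $\gamma=F(t)$. By \eqref{eq_sl2} and induction on $k$,
\begin{equation}\label{eq_partial}
F_{i_1}(t_1)\cdots F_{i_k}(t_k)\in g_k\prod_{p\le k}(s_{i_k}\cdots s_{i_{p+1}}\alpha_{i_p}^\vee)(t_p)\,U^+ .
\end{equation}
Applying $p_{\omega_{i_k}}$ gives
\begin{equation}\label{eq_xt}
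x_k=\prod_{p\le k}t_p^{-d_{pk}},\qquad d_{pk}=\langle\alpha_{i_p}^\vee,s_{i_{p+1}}\cdots s_{i_k}\omega_{i_k}\rangle .
\end{equation}
Thus the Lusztig chart is an isomorphism onto the torus $T=\{x_1\cdots x_n\ne0\}$. Let $\Lambda=H_1(T;\Z)$, with the basis $e_k$ dual to the $t_k$. We write $\langle m,v\rangle$ for the winding number of a monomial $m$ along $v\in\Lambda$. Put
\[
\eta_k=-e_k-\sum_{p>k}a_{i_ki_p}e_p,\qquad \nu_k=\eta_k-\eta_{k^+},\qquad y_k=t_{k^+}/t_k,
\]
where $\nu_k=\eta_k$ for frozen $k$, and $y_k$ is defined only for mutable $k$. The identity $s_{i_{p+1}}\cdots s_{i_k}\omega_{i_k}=\omega_{i_k}-\sum_{p<q\le k}d_{qk}\alpha_{i_q}$ shows that $\langle x_k,\eta_p\rangle$ is $1$ if $p\le k$ and $i_p=i_k$, and is $0$ otherwise. Hence
\begin{equation}\label{eq_dual}
\langle x_k,\nu_p\rangle=\delta_{kp},\qquad \langle x_k/x_{k^-},\eta_p\rangle=\delta_{kp}.
\end{equation}
Finally, for $i\in I$ and $j\in I^P$, set
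\[
\chi_i=\sum_{i_k=i}t_k,\qquad \psi_j=p_{ws_j\omega_j}/p_{w\omega_j}.
\]
The function $\chi_i=p_{s_i\omega_i}\circ\gamma$ is regular on $\Xo$, and the only pole of $\psi_j$ is a simple one along $D^j$. \emph{Leading terms} will refer to the lexicographic order $t_1\gg\dots\gg t_n\gg1$.

\begin{lemma}\label{lem_lie}\hfill
\begin{enumerate}
\item Each component $E$ of $D$ is the toric divisor of an open subset $\C\times(\C^*)^{n-1}$ of $X$ containing $T$. Its ray is $v_E=\eta_{\overline k_i}$ if $E=D_i$, and $v_E=e_{l(j)}$ if $E=D^j$.
\item The form $\Omega=\bigwedge d\log x_k$ has no zeros or poles on $\Xo$, and has a simple pole along each component of $D$.
\item The leading term of $c_k$ is
\[
x_k/x_{k^-}=t_k^{-1}\prod_{p<k}t_p^{\langle\alpha_{i_p}^\vee,\,s_{i_{p+1}}\cdots s_{i_{k-1}}\alpha_{i_k}\rangle}.
\]
\item $\psi_j=c_{k(j)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $D_i$, take the set where $x_p\ne0$ for all $p\ne\overline k_i$, and use \eqref{eq_triangular} and \eqref{eq_dual}. For $D^j$, allow $t_{l(j)}$ to vanish. On $\{t_{l(j)}=0\}$ we get a Lusztig chart of the open cell $Bs_{j^*}wP/P$ of $D^j$. The extended chart is therefore injective, and so it is an open embedding.

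(2) By \eqref{eq_triangular}, $\Omega=dc_1\cdots dc_n/\prod_ix_{\overline k_i}$. The poles are simple by (1).

(3) The displayed equality follows from \eqref{eq_xt}. By \eqref{eq_sl2}, $c_1=1/t_1$, and $c_2,\dots,c_n$ are the coordinates, for the word $(i_2,\dots,i_n)$, of the point
\[
\alpha_{i_1}^\vee(t_1)\,E_{i_1}(1/t_1)\,F_{i_2}(t_2)\cdots F_{i_n}(t_n)B .
\]
The factor $E_{i_1}(1/t_1)$ changes these coordinates by terms divisible by $1/t_1$. The factor $\alpha^\vee_{i_1}(t_1)$ multiplies $c_k$ by $t_1^{\langle\alpha_{i_1}^\vee,\,s_{i_2}\cdots s_{i_{k-1}}\alpha_{i_k}\rangle}$. The claim follows by induction on the length of the word.

(4) With $u_k=s_{i_{k+1}}\cdots s_{i_n}$, we have $g_n=\bar w\prod_k\bar u_k^{-1}F_{i_k}(-c_k)\bar u_k$. The factors lie in distinct negative root subgroups, and the factor with $k=k(j)$ is $F_j(-c_k)$. So the component of $g_nv_{\omega_j}$ of weight $ws_j\omega_j$ is $-c_k\bar w\bar s_jv_{\omega_j}=c_k\overline{ws_j}\,v_{\omega_j}$. Moreover $p_{w\omega_j}(g_n)=1$.
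\end{proof}

In particular $D$ is anticanonical and $\Xo$ is affine.

\subsection{Seeds}\label{sec_seeds}

The functions $x_k$ and the matrix $b_{pk}=\langle y_k,\nu_p\rangle$ form a seed, with $y_k=\prod_px_p^{b_{pk}}$. Up to an overall sign, $(b_{pk})$ is the exchange matrix attached to the reduced word in \cite{BFZ}. The mutation at $k$ replaces $x_k$ by $(1+y_k)x_k^{-1}\prod_px_p^{[-b_{pk}]_+}$, where $[b]_+=\max(b,0)$. It replaces $y_k$ by $1/y_k$, and it multiplies every other $y_p$ by a rational function of $y_k$ \cite[Proposition 3.9]{FZ}.

By a \emph{seed} of $X$ we mean any seed $\seed$ obtained from this initial one by a sequence of mutations. We keep the notation $x_k$, $y_k$, $b_{pk}$, $T$, $\Lambda$ for the data of $\seed$, and $\nu_k$ for the basis of $\Lambda$ dual to the $x_k$.

\begin{proposition}\label{prop_seed}
Every seed has the following properties.
\begin{itemize}
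\item[(S1)] The $x_p$ are regular on $\Xo$, they identify $T=\{\prod x_p\ne0\}$ with $(\C^*)^n$, and $\Omega=\pm\bigwedge d\log x_p$. The $y_k$ are part of a basis of the characters of $T$.
\item[(S2)] For mutable $k$, the subset $Y_k=\{x_p\ne0\text{ for }p\ne k\}$ of $\Xo$ is the hypersurface $\{x_kx_k'=1+y_k\}$ in $\C^2\times(\C^*)^{n-1}$. A Laurent polynomial that is regular on every $Y_k$ is regular on $\Xo$.
\item[(S3)] For each $p$ there is a regular function $\Theta_p$ on $\Xo$ such that $x_p\Theta_p$ is a polynomial in the $y_k$. This polynomial is $1$ if $p$ is frozen. If $p$ is mutable, it is congruent to $1$ modulo $y_p$, and it becomes $1+y_p$ when the other $y_k$ are set to zero.
\end{itemize}
\end{proposition}

\begin{proof}
We first treat the initial seed, for which (S1) is already known.

(S2) On $Y_k$, \eqref{eq_triangular} allows us to replace $c_p$ by $x_p$ for each $p\ne k^+$. After a shift of $c_{k^+}$, the remaining equation is $x_kc'=x_{k^+}-R$, where $R$ is a Laurent polynomial in the $x_p$ with $p<k^+$ and $p\neq k$. We have $R\ne0$, because $x_k$ vanishes somewhere on $Y_k$. By \eqref{eq_dual}, the exponent of $x_k$ in $t_k$ and in $t_{k^+}$ is $-1$, and it is $0$ in the other terms of $\chi_{i_k}$. Hence $t_k+t_{k^+}=t_k(1+y_k)$ is regular on $Y_k$, and so is $(1+y_k)/x_k$. Thus $x_{k^+}-R$ divides $1+y_k$. Since $y_k$ has degree $-1$ in $x_{k^+}$, the two differ by a monomial factor. This describes $Y_k$. The last claim holds because the union of $T$ and the $Y_k$ has complement of codimension at least two in $\Xo$.

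(S3) Put $\omega=\omega_{i_k}$ and $\Theta_k=p_{w_k\omega}\circ\gamma$. By \eqref{eq_partial}, the terms of $\Theta_k$ that involve only $t_1,\dots,t_k$ reduce to $1/x_k$. For frozen $k$ there are no other terms. In general, let $t^m$ be a monomial of $\Theta_k$, and put $d_{qk}=0$ for $q>k$. Comparing weights, we find
\[
x_kt^m=\prod_py_p^{n_p},\qquad n_p=\sum_{q>p,\ i_q=i_p}(m_q-d_{qk}).
\]
Clearly $n_p\ge0$ for $p\ge k$. Let $p<k$. The covector $p_{w_k\omega}$ is fixed by the root subgroups of the roots $w_{q-1}\alpha_{i_q}$ with $q\le p$, since their coroots are nonpositive on $w_k\omega$. By \eqref{eq_partial}, the composite of this covector with $F_{i_1}(t_1)\cdots F_{i_p}(t_p)$ is supported on weights $\le w_p^{-1}w_k\omega$. Hence $\omega-\sum_{q>p}m_q\alpha_{i_q}\le\omega-\sum_{q>p}d_{qk}\alpha_{i_q}$, which gives $n_p\ge0$.

Suppose $n_k=0$. Then $m_q=0$ for all $q>k$, because $F_j$ fixes $v_\omega$ for $j\ne i_k$. So $t^m=1/x_k$. Suppose instead that only $n_k$ is nonzero. Then $n_k=1$ because $d_{kk}=1$. The monomial $y_k/x_k$ comes from the same vector as $1/x_k$, so its coefficient is one.

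For the other seeds we use cluster theory. The exchange matrix has full rank, so (S2) for the initial seed shows that $\C[\Xo]$ is the upper cluster algebra, and that it equals the upper bound of every seed \cite[Corollary 1.7, Proposition 1.8]{BFZ}. Localizing gives the descriptions of $T$ and $Y_k$. The remaining assertions of (S1) hold because mutation preserves $\pm\bigwedge d\log x_p$ and multiplies the exchange matrix by unimodular matrices.

The initial exchange matrix has a maximal green sequence \cite{SW}, and hence so does its negative. Together with full rank, this implies that every theta function belongs to the upper cluster algebra \cite[Theorem 0.3, Proposition 0.14]{GHKK}. Let $\Theta_p$ be the theta function with initial monomial $1/x_p$, expanded in the positive chamber of $\seed$. A broken line with this initial monomial can first bend only at a wall whose function is a series in a monomial divisible by $y_p$. The only wall whose function involves $y_p$ alone is the initial wall, with function $1+y_p$. This gives (S3).
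\end{proof}

\subsection{Lie theoretical mirrors}

Let $\check G$ be the simply connected group with the transposed Cartan matrix. Let $\Xc=\check G/\check P$, where $I^{\check P}=(I^P)^*$. Its longest minimal coset representative is $w^{-1}$. We apply the two previous subsections to $\Xc$ and the reversed word, marking the resulting objects with a check. We write the Lusztig chart of $\Xc$ as $\check F(\tau)=F_{i_n}(\tau_n)\cdots F_{i_1}(\tau_1)$. Rietsch's mirror of $X$ \cite{Rie}, with all quantum parameters equal to one, is $\Xc^\circ$ with the function
\begin{equation}\label{eq_rietsch}
\WR=\sum_{i\in I}\check\chi_i+\sum_{j\in I^P}\check\psi_{j^*}
=\sum_{k=1}^n\tau_k+\sum_{j\in I^P}\frac{p_{w^{-1}s_{j^*}\check\omega_{j^*}}(\check F(\tau))}{p_{w^{-1}\check\omega_{j^*}}(\check F(\tau))}.
\end{equation}
Up to conjugation by $w_0$, this is the expression for the Berenstein--Kazhdan decoration given in \cite[Section 6]{LT}.

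For the initial seed, we identify $\operatorname{Hom}(\Lambda,\C^*)$ with this chart by $\tau_k=z^{\eta_k}$. For any seed, the \emph{dual chart} is $\operatorname{Hom}(\Lambda,\C^*)$ with the coordinates $Z_p=z^{\nu_p}$. The dual charts of two seeds related by the mutation at $k$ are identified birationally by the cluster Poisson transformation
\begin{equation}\label{eq_Xmutation}
Z_k'=Z_k^{-1},\qquad Z_p'=Z_p\,Z_k^{[b_{pk}]_+}(1+Z_k)^{-b_{pk}}\quad(p\ne k).
\end{equation}

The maximal torus of $\check G$ acts on $\Xc^\circ$. It grades the regular functions so that $\tau_k$ has weight $\check\alpha_{i_k}$.

\begin{lemma}\label{lem_dictionary}
For the initial seed and $v\in\Lambda$, the following hold.
\begin{enumerate}
\item The exponent of $\tau_k$ in $z^v$ is $\langle x_k/x_{k^-},v\rangle$, and $z^v$ has weight $\sum_i\langle x_{\overline k_i},v\rangle\check\alpha_i$.
\item The order of $z^v$ along $\check D_i$ is $\langle t_{\underline k_i},v\rangle$. Its order along $\check D^{j^*}$ is $\langle x_k/x_{k^-},v\rangle$ with $k=k(j)$.
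\item A Laurent polynomial $\sum n_vz^v$ is regular on $\Xc^\circ$ if and only if, for every mutable $k$ and every $h>0$, the sum of its terms with $\langle y_k,v\rangle=-h$ is divisible by $(1+z^{\nu_k})^h$.
\item The function $\check\psi_{j^*}$ has weight $w^{-1}\check\alpha_{j^*}$, and it contains $z^{e_{l(j)}}$ with coefficient one.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{eq_dual}. For the rest, note that reversing the word exchanges $\underline k_i$ with $\overline k_i$, and exchanges the two deleted positions.

By Lemma~\ref{lem_lie}(1) for $\Xc$, the order of $\tau_p$ along $\check D_i$ is $-a_{i_pi}$, $-1$ or $0$, according as $p<\underline k_i$, $p=\underline k_i$ or $p>\underline k_i$. This equals $\langle t_{\underline k_i},\eta_p\rangle$. By the same lemma, $\check D^{j^*}$ is given by $\tau_{k(j)}=0$. This proves (2).

The pair $(k,k^+)$ gives a mutable variable $\check x$ of $\Xc$, with $\check y=\tau_k/\tau_{k^+}=z^{\nu_k}$. The exponent of $\check x$ in $\tau_p$ is $-1$ for $p=k,k^+$, is $-a_{i_pi_k}$ for $k<p<k^+$, and is $0$ otherwise. This equals $\langle y_k,\eta_p\rangle$. So (3) is (S2) for $\Xc$.

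The weight in (4) is read off from \eqref{eq_rietsch}. Let $l=l(j)$. By Lemma~\ref{lem_lie}(3) and (4) for $\Xc$, the leading term of $\check\psi_{j^*}$ is
\[
\tau_l^{-1}\prod_{p>l}\tau_p^{\langle\alpha_{i_l}^\vee,\,s_{i_{l+1}}\cdots s_{i_{p-1}}\alpha_{i_p}\rangle}.
\]
This is $z^{e_l}$, by (1) and the formula for $x_p/x_{p^-}$.
\end{proof}

\section{Lagrangian Floer theory and holomorphic convexity}

\subsection{Monotone Lagrangian tori}

A Lagrangian torus $L\subset X$ is \emph{monotone} if the area of every class $\beta\in\pi_2(X,L)$ is half of its Maslov index. We give $L$ its translation invariant spin structure. For $\beta$ of Maslov index two and a generic compatible almost complex structure $J$, let $n_\beta$ be the degree of the evaluation map on the moduli space of disks with one boundary marked point. The \emph{disk potential} is
\[
W_L=\sum_\beta n_\beta\,z^{\partial\beta}\in\C[H_1(L;\Z)].
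\]
It does not depend on $J$, and it is constant along smooth families of K\"ahler forms and monotone tori; see \cite{Aur,She}.

Every rational curve in a flag manifold has Chern number at least two. So Gromov compactness shows that a class with $n_\beta\ne0$ contains a disk that is holomorphic for the standard complex structure. We also recall that the disks $\mathbb D\times\{\mathrm{pt}\}$ on a product torus in $\C\times(\C^*)^{n-1}$ are regular and have count $+1$ \cite{Cho,CO}.

\begin{lemma}\label{lem_constant}
The constant term of $W_L$ is zero.
\end{lemma}

\begin{proof}
Let $\partial\beta=0$. Choose $J$ generic and close to the standard structure, so that there are no spheres of Chern number one. The marked moduli space is then a circle bundle over a closed manifold of dimension $n-1$, and the evaluation map is null-homotopic on each fiber. By the Gysin sequence, the pullback of each class in $H^1(L;\R)$ comes from the base. A product of $n$ such classes vanishes, so $n_\beta=0$.
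\end{proof}

\subsection{Liouville subdomains}

Let $(M,\theta)$ be a Liouville domain, and let $h$ be a defining function of $\partial M$ that increases outwards. We call $J$ \emph{adapted} if $\theta\circ J$ is a positive multiple of $dh$ along $\partial M$. The next lemma is the integrated maximum principle of Abouzaid and Seidel \cite[Lemma 7.2]{AS}.

\begin{lemma}\label{lem_max}
Let $M$ be a Liouville subdomain of a symplectic manifold, and let $J$ be adapted. Let $\varphi$ be a $J$-holomorphic disk or Floer strip whose boundary lies in the interior of $M$. Then $\int\varphi^*\omega\ge\int_\partial\varphi^*\theta$, and equality holds if and only if the image of $\varphi$ lies in $M$.
\end{lemma}

\begin{proof}
We may take $J$ adapted along all nearby level sets of $h$. Let $\Sigma$ be the part of the domain that is mapped outside such a level set, chosen transverse to $\varphi$. By Stokes' theorem, the difference of the two sides is $\int_\Sigma\varphi^*\omega-\int_{\partial\Sigma}\varphi^*\theta$. Since $J$ is adapted, $\varphi^*\theta\le0$ on $\partial\Sigma$. So the difference is positive unless $\Sigma$ is empty.
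\end{proof}

Suppose $L$ lies in the interior of $M$, and area is a positive multiple of the Maslov index on $\pi_2(M,L)$. Counting the Maslov two disks in $M$ for an adapted $J$ defines a \emph{local potential} $W_L^M$. These disks have minimal area and do not reach $\partial M$. Hence $W^M_L$ is independent of $J$ and is invariant under isotopies through such tori. By Lemma~\ref{lem_max}, it does not change when $M$ is replaced by a Liouville subdomain containing $L$. Since a Maslov two disk on a monotone torus in $X$ has area one, the lemma also gives the following.

\begin{corollary}\label{cor_local}
Let $L$ be a monotone torus in the interior of a Liouville subdomain $M\subset X$. Every exponent $v$ of $W_L$ satisfies $\int_v\theta\le1$, and the terms with $\int_v\theta=1$ add up to $W_L^M$.
\end{corollary}

\subsection{Holomorphically convex tori}\label{sec_convex}

Let $X=G/P$ and let $\sigma$ be a section with divisor $D$. A \emph{K\"ahler potential} is a function $\phi=-\log\|\sigma\|^2$ on $\Xo$, defined by a Hermitian metric of positive curvature. We normalize $d^c$ so that the K\"ahler form is $dd^c\phi$. A totally real $n$-torus $L\subset\Xo$ is \emph{graded} if the phase of $\Omega|_L$ is null-homotopic. It is \emph{exact for $\phi$} if $d^c\phi|_L$ is exact. If both conditions hold, then a class $\beta$ has area $\beta\cdot D$ and Maslov index $2\beta\cdot D$, so $L$ is monotone.

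The link between holomorphic convexity and Lagrangian submanifolds goes back to Duval and Sibony \cite{DS}. We need the following simple version.

\begin{lemma}\label{lem_kahler}\hfill
\begin{enumerate}
\item Let $K\subset\Xo$ be compact and holomorphically convex, and let $\psi$ be strictly plurisubharmonic near $K$. Then some K\"ahler potential equals a positive multiple of $\psi$ near $K$.
\item A holomorphically convex totally real torus is exact for some K\"ahler potential.
\item If $L$ is exact for $\phi$, then every $C^\infty$-close torus is exact for a small perturbation of $\phi$ supported near $L$.
\end{enumerate}
Hence a graded, totally real, holomorphically convex torus has a well-defined disk potential, which is invariant under isotopies through such tori.
\end{lemma}

\begin{proof}
(1) There is a strictly plurisubharmonic function $\psi_0$ on $\Xo$ that is negative on $K$ and positive outside a small neighborhood $V$ of $K$ \cite[Theorem 5.1.6]{Hor}. For large $C$, take the regularized maximum of $\psi$ and $C\psi_0$ on $V$, and $C\psi_0$ elsewhere. This gives a strictly plurisubharmonic $\psi_1$ on $\Xo$ that equals $\psi$ near $K$. Let $\phi_0$ be a K\"ahler potential with $\phi_0<-1$ on $K$. Choose $\varepsilon>0$ with $|\varepsilon\psi_1|<1/2$ on the compact set $\{\phi_0\le2\}$. Take the regularized maximum of $\varepsilon\psi_1$ and $\phi_0$ on this set, and $\phi_0$ elsewhere.

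(2) Apply (1) to the squared distance from the torus.

(3) On a totally real submanifold $L'$, every small one-form is the restriction of $d^cf$ for a small function $f$ that vanishes on $L'$ and is supported near it. Use this to correct $d^c\phi|_{L'}$.

For the last claim, note that the potentials for which a given torus is exact form a convex set. By (3), the disk potential is locally constant.
\end{proof}

Fix a seed. For $\rho\in\R_{>0}^n\subset T$, let $\iota_\rho$ be the translation by $\rho$, and let $L(\rho)=\{|x_p|=\rho_p\text{ for all }p\}$. This torus is graded by (S1). If $y_k(\rho)=1$, then $\iota_\rho$ extends to an automorphism of $Y_k$.

\begin{lemma}\label{lem_runge}\hfill
\begin{enumerate}
\item If all $y_q(\rho)$ are small enough, then $L(\rho)$ is holomorphically convex in $\Xo$.
\item Let $k$ be mutable and let $K_0\subset Y_k$ be compact. Suppose that $y_k(\rho)=1$ and that the other $y_q(\rho)$ are small enough. If a compact set $K\subset K_0$ is holomorphically convex in $Y_k$, then $\iota_\rho(K)$ is holomorphically convex in $\Xo$.
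\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), put $Y=T$ and let $K=K_0$ be the unit torus. In case (2), put $Y=Y_k$. The function $h=\sum_p(|x_p/\rho_p|^2+|\rho_p\Theta_p|^2)$ is plurisubharmonic on $\Xo$. Let the relevant $y_q(\rho)$ tend to zero. By (S3), $\iota_\rho^*(\rho_p\Theta_p)$ tends to $1/x_p$, except that it tends to $x_k'$ when $p=k$ in case (2). The convergence takes place in a finite-dimensional subspace of $\C[Y]$, so it is locally uniform on $Y$. Thus $\iota_\rho^*h$ converges locally uniformly to a proper function on $Y$.

It follows that there are a relatively compact open set $V\subset Y$ and a constant $C$ such that $\iota_\rho(K_0)\subset V$, with $h<C-1$ on $\iota_\rho(K_0)$ and $h>C$ on $\partial V$. The function equal to $h$ on $V$ and to $\max(h,C)$ elsewhere is plurisubharmonic on $\Xo$. Its sublevel set $K'=V\cap\{h\le C-1\}$ is compact, and it is holomorphically convex because $\Xo$ is Stein. By the Oka--Weil theorem, every holomorphic function on $Y$ is a uniform limit on $K'$ of holomorphic functions on $\Xo$. So the hull of $\iota_\rho(K)$ in $\Xo$ is contained in its hull in $Y$.
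\end{proof}

The parameters $\rho$ in (1) form a connected set. The tori $L(\rho)$ therefore define one monotone torus $L_\seed$ up to symplectomorphism, with $H_1(L_\seed;\Z)=\Lambda$.

\subsection{Wall-crossing}

The next statement and its proof are due to Pascaleff and Tonkonog \cite[Theorem 1.1]{PT}. They assume that the divisor is smooth, so we recall the argument.

\begin{proposition}\label{prop_PT}
Let $M\subset\Xo$ be a Liouville subdomain for $d^c\phi$. Let $L_0,L_1$ be exact graded tori in its interior, with rank one local systems $z,z'$. If their Floer cohomology in $M$ is nonzero, then $W_{L_0}(z)=W_{L_1}(z')$.
\end{proposition}

\begin{proof}
Make the tori transverse and choose generic adapted almost complex structures. A strip $\varphi$ in $X$ has area $\varphi\cdot D+\int_\partial\varphi^*d^c\phi$. By Lemma~\ref{lem_max}, $\varphi\cdot D\ge0$, with equality exactly for the strips in $M$. Sorting strips by $\varphi\cdot D$, we write the Floer operator in $X$ as $d=d_0+d_1+\cdots$, where $d_0$ is the differential in $M$. Monotone Floer theory gives $d^2=\pm(W_{L_0}(z)-W_{L_1}(z'))\,\mathrm{id}$ \cite[Section 2]{She}. The right side counts disks with intersection number one with $D$, so it equals $d_0d_1+d_1d_0$. If it were nonzero, $d_0$ would be acyclic.
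\end{proof}

The local model is $S=\{xx'=1+y\}\subset\C^2\times\C^*$, with the K\"ahler potential $\psi_S=|x|^2+|x'|^2+(\log|y|)^2$. Let $\Gamma\subset\C^*\setminus\{-1\}$ be a simple closed curve around $0$. The torus $S_\Gamma=\{y\in\Gamma,\ |x|=|x'|\}$ is Lagrangian and graded, and its exactness is one condition on the area enclosed by $\Gamma$. Choose curves $\Gamma_0,\Gamma_1$ that satisfy this condition and cross at two points, such that only $\Gamma_1$ encloses $-1$. Let $(z_x,z_y)$ denote the holonomies along the basis of $H_1(S_\Gamma;\Z)$ dual to the winding numbers of $(x,y)$. We use Seidel's computation \cite[Section 11]{Sei}, see also \cite[Section 4]{PT}:
\begin{equation}\label{eq_seidel}
HF\big((S_{\Gamma_0},z),(S_{\Gamma_1},z')\big)\ne0\quad\text{if}\quad z_x=z_x'\ \text{ and }\ z_y=z_y'(1+z_x).
\end{equation}
The strips here are the sections over the two bigons between the curves. There are two families over the bigon that contains $-1$, and one over the other. The substitution in \eqref{eq_seidel} carries the potential $z_y$ of the Chekanov torus in $\C^2$ to the potential $z_y'(1+z_x')$ of the Clifford torus, as in \cite{Aur}.

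\section{Disk potential functions for flag manifolds}

\subsection{Main results}

For an orthogonal flag manifold, let $L=\Phi^{-1}(\mathbf u_0)$, and let $z_{j,i}$ be the holonomy along $\vartheta_{j,i}$.

\begin{theorem}\label{thm_A}
The torus $L$ is monotone, and $W_L=\sum_{v\in\cV}z^v$. Equivalently, $W_L$ has one monomial with coefficient one for each facet of $\Delta$, together with the term $2z_{2r+1,r}$ if $N\ge2r+2$.
\end{theorem}

\begin{example}
For $r=1$ and $N=n+2\ge4$, we obtain the formula of \cite{Kim21} for the quadric. For the complete flag manifold of $\SO(6)$,
\begin{align*}
W_L={}&\frac1{z_{5,1}}+z_{5,1}+\frac1{z_{5,2}}+2z_{5,2}+\frac{z_{5,1}}{z_{4,1}}+\frac{z_{4,1}}{z_{5,2}}+\frac{z_{4,1}}{z_{3,1}}\\
&+(z_{5,2}+z_{3,1})\Big(z_{4,2}+\frac1{z_{4,2}}\Big)+z_{3,1}\Big(z_{2,1}+\frac1{z_{2,1}}\Big).
\end{align*}
\end{example}

\begin{corollary}
In every orthogonal flag manifold, the monotone GZ torus is non-displaceable by Hamiltonian isotopies.
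\end{corollary}

\begin{proof}
The coefficients of $W_L$ are positive, and its Newton polytope contains the origin in its interior. So $W_L$ attains a minimum on $\R_{>0}^n$. At a critical point of $W_L$, the Floer cohomology of $L$ is nonzero \cite{FOOO}.
\end{proof}

Now let $X=G/P$ be arbitrary.

\begin{theorem}\label{thm_B}
For every seed $\seed$ of $X$, the disk potential of $L_\seed$ is the function $\WR$ written in the dual chart of $\seed$. For the initial seed, it is \eqref{eq_rietsch} with $\tau_k=z^{\eta_k}$.
\end{theorem}

\begin{example}
The adjoint variety of $G_2$ has dimension five. The torus of its initial seed has disk potential
\[
\tau_1+\dots+\tau_5+\frac{\tau_1\tau_2(\tau_3+\tau_5)^2+(\tau_1+\tau_3)\tau_4\tau_5^2}{\tau_1\tau_2\tau_3^2\tau_4\tau_5}.
\]
\end{example}

\subsection{Relation with other works}

The bound on the Newton polytope in Proposition~\ref{prop_newton} is an instance of a general result of Shelukhin, Tonkonog and Vianna \cite{STV}. The coefficient one at its vertices is known for toric degenerations \cite{GM,BGM}. We prove both directly for GZ systems. The new part of Theorem~\ref{thm_A} is the determination of all the other coefficients. The local models $T^*S^2$ and $T^*\SO(3)$ that we use were singled out in \cite{Kim21,KLZ}.

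The idea of determining a Laurent polynomial from its mutations underlies the theory of maximally mutable Laurent polynomials \cite{CKPT}. Exact tori in cluster charts also appear in the work of Hu and Shende \cite{HS} on cluster varieties. In \cite{CKKP,Kim26}, the conjectural superpotential is described as a sum of theta functions in the sense of \cite{GHKK}. We work with Rietsch's function throughout.

Theorems~\ref{thm_A} and~\ref{thm_B} are proved in the next two sections. Section~\ref{sec_effective} restricts the classes that can contribute, and Section~\ref{sec_counting} finds their counts.

\section{Effective disk classes}\label{sec_effective}

\subsection{Gelfand--Zeitlin tori}

Let $v$ be a vertex of $\operatorname{conv}\cV$, and let $\mathbf u_*$ be a relative interior point of the corresponding facet of $\Delta$. By Lemma~\ref{lem_polytope}(3) and the classification of toric manifolds \cite{KL}, over a neighborhood of the segment $[\mathbf u_*,\mathbf u_0]$ the map $\Phi$ is isomorphic to the standard moment map of $\C\times T^*T^{n-1}$. In this model $L$ is a product torus. It bounds a disk with boundary $v$, Maslov index two, and area $\langle v,\mathbf u_0-\mathbf u_*\rangle=1$. These boundaries span $H_1(L;\R)$, and $X$ is monotone. Hence $L$ is monotone.

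\begin{proposition}\label{prop_newton}
Every exponent of $W_L$ is a nonzero lattice point of $\operatorname{conv}\cV$.
\end{proposition}

\begin{proof}
Let $\mathbf u'$ be an interior point of $\Delta$. Choose a smooth convex body in the interior of $\Delta$ that contains $\mathbf u'$ and $\mathbf u_0$ in its interior. Its preimage is a Liouville subdomain for $\theta=\sum_p(u_p-u_p')\,d\vartheta_p$. By Corollary~\ref{cor_local}, each exponent $v$ satisfies $\langle v,\mathbf u'-\mathbf u_0\rangle\ge-1$. As $\mathbf u'$ was arbitrary, $v\in\operatorname{conv}\cV$ by Lemma~\ref{lem_polytope}(1). Finally, $v\ne0$ by Lemma~\ref{lem_constant}.
\end{proof}

\subsection{The torus of the initial seed}\label{sec_initial}

Represent $L_\seed$ by a torus $L(\rho)$ on which $|t_1|\gg\dots\gg|t_n|\gg1$. We may assume that, on this torus, the leading term of each $c_k$ and of each $\chi_i$ is larger in modulus than the sum of the other terms.

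A holomorphic disk $\varphi$ of Maslov index two meets $D$ exactly once, transversally, at a point of a single component $E$. Accordingly we write $W_{L_\seed}=\sum_EW_E$. For a regular function $f$ on $\Xo$, the order of $f\circ\varphi$ at that point is at least $\ord_Ef$. If a monomial $m$ dominates $f$ on $L(\rho)$, then the argument principle gives
\begin{equation}\label{eq_winding}
\langle m,\partial\varphi\rangle\ge\ord_Ef,
\end{equation}
with equality when $f$ is a unit on $\Xo$.

\begin{proposition}\label{prop_poles}\hfill
\begin{enumerate}
\item $W_{D_i}$ is homogeneous of weight $\check\alpha_i$, and $W_{D^j}$ is homogeneous of weight $w^{-1}\check\alpha_{j^*}$.
\item $W_{D_i}$ is a linear combination of the $\tau_k$ with $i_k=i$.
\item $W_{D^j}$ has at most a simple pole along $\check D^{j^*}$, and it has no pole along the other components of $\check D$.
\end{enumerate}
\end{proposition}

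\begin{proof}
(1) Apply \eqref{eq_winding} to the units $x_{\overline k_i}$. By Lemma~\ref{lem_dictionary}(1), every monomial of $W_E$ has the weight of $z^{v_E}$. Now use Lemmas~\ref{lem_lie}(1) and~\ref{lem_dictionary}(4).

(2) The functions $c_k$ are regular along $D_i$. By \eqref{eq_winding} and Lemmas~\ref{lem_lie}(3) and~\ref{lem_dictionary}(1), $W_{D_i}$ is a polynomial in $\tau$. Its weight is a simple root, so it is linear.

(3) Let $z^v$ be a monomial of $W_{D^j}$. Each $\chi_i$ is a polynomial in $t$, so it is regular along $D^j$. Its leading term is $t_{\underline k_i}$, and therefore $\langle t_{\underline k_i},v\rangle\ge0$. For $j'\in I^P$ and $k=k(j')$, the function $c_k=\psi_{j'}$ has order at least $-\delta_{jj'}$ along $D^j$. Therefore $\langle x_k/x_{k^-},v\rangle\ge-\delta_{jj'}$. By Lemma~\ref{lem_dictionary}(2), these are the required bounds.
\end{proof}

\section{Computing counting invariants}\label{sec_counting}

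\subsection{Gelfand--Zeitlin tori}

\begin{lemma}\label{lem_vertex}
If $v$ is a vertex of $\operatorname{conv}\cV$, then $z^v$ has coefficient one in $W_L$.
\end{lemma}

\begin{proof}
Use the model $\C\times T^*T^{n-1}$ of Section~\ref{sec_effective}, with the Liouville form $\theta$ whose vector field covers the radial field centered at $\mathbf u_*$. The preimage $M$ of a thin smooth convex neighborhood of $[\mathbf u_*,\mathbf u_0]$ is a Liouville subdomain, and $\int_v\theta=1$. By Corollary~\ref{cor_local}, the coefficient can be computed in $M$, and hence in a large sublevel set of the standard K\"ahler potential on $\C\times(\C^*)^{n-1}$. The standard complex structure is adapted there, and the count is one.
\end{proof}

It remains to treat the vectors $e_b$. Fix a free position $b=(2k+1,k)$, and put $c=(2k,k)$ and $a=(2k+2,k+1)$. Let $K$ be the fiber of $\Phi$ over $\mathbf u_0-e_b$. Among the inequalities that involve a free position, only $u_b\ge\pm u_a$ and $u_b\ge\pm u_c$ are equalities at this point. Hence all free positions other than $b$ are isolated near $K$. They generate an action of $T^{n-1}$ with moment map $\mu=(u_p-u_{0,p})_{p\ne b}$. Let $T'$ be the subtorus generated by the free positions other than $a,b,c$.

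\begin{lemma}\label{lem_fiber}
The fiber $K$ is Lagrangian. If $k<r$, then $K\cong T'\times\SO(3)$. If $k=r$, then $K\cong T'\times S^2$, and $T^{n-1}=T'\times S^1$ acts by translations and by rotations about an axis.
\end{lemma}

\begin{proof}
On $K$, the kernels of $A^{(2k)}$, $A^{(2k+1)}$ and $A^{(2k+2)}$ have dimensions $2$, $3$ and $2$. We apply \eqref{eq_charpoly}. The column added to $A^{(2k)}$ has no component in $\ker A^{(2k)}$. The next column has a component $\xi_0$ of fixed positive length in $V=\ker A^{(2k+1)}$, and $\ker A^{(2k+2)}$ is the plane $\xi_0^\perp\subset V$. If $k<r$, the column after that has a component of fixed positive length in this plane. If $k=r$, there is no such component. Every other choice is an angle, which is rotated by one factor of $T'$.

So for fixed $A\in K$, the map $(t,g)\mapsto t\cdot(gAg^{-1})$ identifies $K$ with $T'\times\SO(V)$ if $k<r$, and with $T'\times\SO(V)/\SO(2)$ if $k=r$. The circle of $c$ acts on the second factor by the rotations of $\ker A^{(2k)}\subset V$. Finally, $K$ has dimension $n$ and lies in $\mu^{-1}(0)$, and its generic $T^{n-1}$-orbit has dimension $n-1$. Hence it is Lagrangian.
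\end{proof}

\begin{proposition}\label{prop_kappa}
The coefficient $\kappa$ of $z_b$ in $W_L$ is $0$ if $k<r$, and is $2$ if $k=r$.
\end{proposition}

\begin{proof}
We first construct a Liouville subdomain that contains both $K$ and $L$. Let $\mathcal N\subset T^*K$ be a $T^{n-1}$-invariant Weinstein neighborhood of $K$, with its canonical form $\theta_K$. Choose $0<\delta<\varepsilon<1/4$ so small that $\{|\mu|\le\delta,\ u_b\le3\varepsilon\}\subset\mathcal N$. Put $\mathcal R=\{|\mu|\le\delta,\ u_b\le3/2\}$. The part of $\mathcal R$ where $u_b\ge\varepsilon$ lies over the interior of $\Delta$.

On a torus fiber in $\mathcal N$, the period of $\theta_K$ along $\vartheta_p$ is $\mu_p$ for $p\ne b$. Its period along $\vartheta_b$ is $u_b$ plus a constant, by Stokes' theorem. The constant is zero, because these loops have bounded length and $\theta_K$ vanishes on $K$. So on $\{\varepsilon\le u_b\le3\varepsilon\}\cap\mathcal R$, the forms $\theta_K$ and $\sum_{p\ne b}\mu_p\,d\vartheta_p+u_b\,d\vartheta_b$ differ by the differential of a $T^{n-1}$-invariant function. Cutting off this function, we obtain an invariant primitive $\theta$ on $\mathcal R$. It equals the first form for $u_b\le\varepsilon$ and the second for $u_b\ge2\varepsilon$.

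The Liouville field $Z$ of $\theta$ satisfies $Z\mu=\mu$ everywhere, and $Zu_b=u_b$ for $u_b\ge2\varepsilon$. Let $f$ be a smooth function that vanishes on $(-\infty,1]$, has positive derivative on $(1,\infty)$, and satisfies $f(3/2)>1$. Then $Z$ points outwards along the boundary of
\[
M=\{|\mu|^2/\delta^2+f(u_b)\le1\}\subset\mathcal R .
\]
Thus $M$ is a Liouville subdomain. On $L$ we have $\int_v\theta=v_b$. By Corollary~\ref{cor_local}, $W_L^M$ is the sum of the terms of $W_L$ with $v_b=1$.

Suppose $k<r$. Decreasing $u_b$ at fixed angles deforms $M$ into $\mathcal N$, which gives a homomorphism $\pi_1(M)\to\pi_1(K)$. As $u_b\to0$, a subsequence of the loops $\vartheta_b$ converges to a loop in $K$ given by conjugation by a full rotation of $V$ about an axis. This loop is the nontrivial element of $\pi_1(\SO(3))$. So $\vartheta_b$ bounds no disk in $M$, and $\kappa=0$.

Suppose $k=r$. By Proposition~\ref{prop_newton} and Lemmas~\ref{lem_polytope} and~\ref{lem_vertex},
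\[
W_L^M=z_b(z_c+\kappa+z_c^{-1}).
\]
We claim that the sum of the coefficients of $W_L^M$ depends only on $n$. For $0<s\le1$, let $L_s=\{\mu=0,\ u_b=s\}$. The class of $\theta|_{L_s}$ is $s$ times that of $\theta|_L$. So these tori are monotone in $M$, and they have the same local potential. For small $s$, the torus $L_s$ lies in a disk bundle of $K$ on which $\theta=\theta_K$. We may therefore compute its local potential in $T^*K=T^*(T'\times S^2)$.

In $T^*K$, the torus $T^{n-1}$ acts freely on $\mu^{-1}(0)\setminus K$, with quotient a cylinder $S^1\times(0,\infty)$. The torus $L_s$ is the preimage of an embedded circle that separates the two ends. An isotopy of this circle to $S^1\times\{1\}$ lifts to a Lagrangian isotopy. Along it, the class of $\theta_K$ changes only by a positive factor, so the tori stay monotone. The final torus in $T^*(T^{n-2}\times S^2)$ does not depend on $X$, which proves the claim.

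For the quadric of dimension $n$, the main theorem of \cite{Kim21} gives $W_L^M=z_b(z_c+2+z_c^{-1})$. Hence $\kappa=2$ for every $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_A}]
Monotonicity was shown in Section~\ref{sec_effective}. Proposition~\ref{prop_newton} and Lemma~\ref{lem_polytope}(2) list the possible monomials. Lemma~\ref{lem_vertex} and Proposition~\ref{prop_kappa} give their coefficients.
\end{proof}

\subsection{The tori of the seeds}

\begin{proposition}\label{prop_mutation}
Let $\seed'$ be the mutation of a seed $\seed$ at $k$. Then $W_{L_\seed}$ and $W_{L_{\seed'}}$ agree under \eqref{eq_Xmutation}. Moreover, for each $h>0$, the sum of the terms $n_vz^v$ of $W_{L_\seed}$ with $\langle y_k,v\rangle=-h$ is divisible by $(1+z^{\nu_k})^h$.
\end{proposition}

\begin{proof}
Complete $y_k$ to a basis $y_k,q_1,\dots,q_{n-2}$ of the monomials in the $x_p$ with $p\ne k$. By (S2), this identifies $Y_k$ with $S\times(\C^*)^{n-2}$, where $(x,x',y)=(x_k,x_k',y_k)$. Put
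\[
\psi=\psi_S+\sum_a(\log|q_a|)^2,\qquad L_0=S_{\Gamma_0}\times T^{n-2},\qquad L_1=S_{\Gamma_1}\times T^{n-2}.
\]
Let $M$ be a regular sublevel set of $\psi$ that contains $L_0$ and $L_1$ in its interior. It is holomorphically convex in $Y_k$.

Consider the totally real tori $\{y\in\Gamma,\ |x|=f(y)\}\times T^{n-2}$, where $f$ is a positive smooth function on $\Gamma$. They are holomorphically convex in $Y_k$. Indeed, the hull of such a torus lies over $\Gamma\times T^{n-2}$. Laurent polynomials in $y$ are dense in $C(\Gamma)$, so on the hull we have $|x|\le f(y)$ and $|x'|\le|1+y|/f(y)$. Both are equalities, since $xx'=1+y$. Fix a small $\varepsilon>0$. Through tori of this kind, isotope $L_0$ to $\{|x|=1,\ |y|=\varepsilon\}\times T^{n-2}$, and isotope $L_1$ to $\{|x'|=1,\ |y|=1/\varepsilon\}\times T^{n-2}$.

Let $K_0$ be a compact set containing $M$ and both isotopies. Move everything by $\iota_\rho$, with $\rho$ as in Lemma~\ref{lem_runge}(2). The two final tori become orbits of the compact tori in the charts of $\seed$ and $\seed'$. If the $y_q(\rho)$ with $q\ne k$ are small enough, then all the $y$-variables of $\seed$ are small on the first orbit, and all those of $\seed'$ are small on the second. By Lemma~\ref{lem_kahler}, the tori $\iota_\rho(L_0)$ and $\iota_\rho(L_1)$ have the disk potentials of $L_\seed$ and $L_{\seed'}$.

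By Lemma~\ref{lem_kahler}(1), there is a K\"ahler potential that is a multiple of $\psi\circ\iota_\rho^{-1}$ near $\iota_\rho(M)$. Identify both $H_1(L_0;\Z)$ and $H_1(L_1;\Z)$ with the lattice $\Lambda$ of $\seed$, using the winding numbers of the $x_p$. By \eqref{eq_seidel}, the K\"unneth formula and Proposition~\ref{prop_PT},
\[
W_{L_\seed}(z)=W_{L_{\seed'}}(z')\quad\text{whenever}\quad z^v=z'^{\,v}(1+z'^{\,\nu_k})^{\langle y_k,v\rangle}\ \text{ for all }v\in\Lambda.
\]
The right side is a Laurent polynomial in $z'$, which gives the divisibility. On $L_1$, the function $1+y_k$ has the same winding numbers as $y_k$. So the basis dual to the cluster of $\seed'$ consists of $-\nu_k$ and the vectors $\nu_p+[b_{pk}]_+\nu_k$ for $p\ne k$. In this basis the substitution is \eqref{eq_Xmutation}.
\end{proof}

We return to the initial seed and the notation of Section~\ref{sec_initial}.

\begin{lemma}\label{lem_basic}
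For each component $E$ of $D$, the coefficient of $z^{v_E}$ in $W_E$ is one.
\end{lemma}

\begin{proof}
Let $\varphi$ be a holomorphic disk of Maslov index two with boundary class $v_E$, meeting $E$ at $\varphi(0)$. The function $x_k\circ\varphi$ is holomorphic away from $0$. Its order at $0$ is at least $\ord_Ex_k=\langle x_k,v_E\rangle$, which is its winding number. So it has exactly this order at $0$, and it has no other zeros. Its modulus is constant on the boundary, and hence $x_k\circ\varphi(\zeta)$ is a constant multiple of $\zeta^{\langle x_k,v_E\rangle}$. Thus $\varphi$ is a standard disk in the chart $\C\times(\C^*)^{n-1}$ of Lemma~\ref{lem_lie}(1). These disks are regular and have count one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_B}]
By Proposition~\ref{prop_mutation}, it suffices to treat the initial seed. By the same proposition and Lemma~\ref{lem_dictionary}(3), $W_{L_\seed}$ is a regular function on $\Xc^\circ$. The weights in Proposition~\ref{prop_poles}(1) are pairwise distinct, because $w^{-1}\check\alpha_{j^*}$ is a negative root. So the $W_E$ are the homogeneous components of $W_{L_\seed}$, and each of them is regular on $\Xc^\circ$.

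By Proposition~\ref{prop_poles}(2), $W_{D_i}=\sum_{i_k=i}n_k\tau_k$. Let $k$ be mutable with $i_k=i$. The terms of $W_{D_i}$ with $\langle y_k,v\rangle=-1$ are $n_k\tau_k+n_{k^+}\tau_{k^+}$. Their sum is divisible by $1+\tau_k/\tau_{k^+}$, so $n_k=n_{k^+}$. Lemma~\ref{lem_basic} gives $n_{\overline k_i}=1$. Therefore $W_{D_i}=\check\chi_i$.

By Proposition~\ref{prop_poles}(3), the product of $W_{D^j}$ with $p_{w^{-1}\check\omega_{j^*}}$ is a global section of the line bundle $\mathcal O(\check D^{j^*})$ on $\Xc$. By the Borel--Weil theorem, these sections form the dual of the representation with highest weight $\check\omega_{j^*}$. Since $W_{D^j}$ and $\check\psi_{j^*}$ have the same weight, this section has the weight of $p_{w^{-1}s_{j^*}\check\omega_{j^*}}$. That weight is extremal, so its weight space is one-dimensional. Hence $W_{D^j}$ is a multiple of $\check\psi_{j^*}$. Both contain $z^{e_{l(j)}}$ with coefficient one, by Lemmas~\ref{lem_basic} and~\ref{lem_dictionary}(4). Therefore $W_{D^j}=\check\psi_{j^*}$.

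Summing over the components of $D$ gives \eqref{eq_rietsch}.
\end{proof}

\subsection{Toric degenerations}

Finally, we compare $L_\seed$ with the tori of Harada and Kaveh \cite{HK}. Let $\varpi$ be a one-parameter subgroup of the chart $T$ of $\seed$ such that $y_k(\varpi(\varepsilon))\to0$ as $\varepsilon\to0$ for every mutable $k$. Let $f_0,\dots,f_m$ be a basis of $H^0(X,\mathcal O(dD))$ for some $d>0$. Assume that
\[
\varepsilon^{-\langle x^{g_a},\varpi\rangle}f_a(\varpi(\varepsilon)x)\longrightarrow x^{g_a}\qquad(\varepsilon\to0),
\]
where the $g_a$ affinely generate the character lattice and $0$ is interior to their convex hull. Assume also that the images $X_\varepsilon\subset\C P^m$ of $X$ under $[\varepsilon^{-\langle x^{g_a},\varpi\rangle}f_a]$ degenerate to the toric variety $X_0$ of the $g_a$. We use $1/d$ times the Fubini--Study form.

The string degenerations have this form for the initial seed. Indeed, the string polytope is the Newton--Okounkov body for the leading terms in $t$ \cite{Kav}, and $\varpi$ can be chosen to induce the lexicographic order on the finitely many monomials involved. The origin is an interior point because $x_p$ and $\Theta_p$ have opposite leading exponents.

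\begin{proposition}\label{prop_degeneration}
Let $L_\varepsilon\subset X_\varepsilon$ be the symplectic parallel transport of the toric fiber $L_0\subset X_0$ over the origin. Then $L_1$ is monotone and has the same disk potential as $L_\seed$.
\end{proposition}

\begin{proof}
Parallel transport is a symplectomorphism for $\varepsilon>0$, so we may take $\varepsilon$ small. Use the coordinates on $T$ translated by $\varpi(\varepsilon)$. The K\"ahler potentials $\phi_\varepsilon$ of the $X_\varepsilon$ then converge smoothly on compact sets to $\phi_0=\frac1d\log\sum|x^{g_a}|^2$. This function is strictly plurisubharmonic, and it is critical along the orbit $L_0$. Parallel transport preserves the periods of $d^c\phi_\varepsilon$. Hence $L_\varepsilon$ is exact for $\phi_\varepsilon$, and it converges smoothly to $L_0$.

Near $L_0$, the $\phi_\varepsilon$ are uniformly strictly plurisubharmonic. So the perturbations of Lemma~\ref{lem_kahler}(3) apply along a short isotopy from $L_\varepsilon$ to $L_0$, uniformly for small $\varepsilon$. In the original coordinates, this isotopy ends at a torus $L(\rho)$ with all $y_k(\rho)$ small, which represents $L_\seed$.
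\end{proof}

\section{Final remarks}

Both theorems concern monotone tori. We do not treat the other GZ fibers, whose disk counts may depend on the almost complex structure. We also do not know whether the GZ torus of an orthogonal flag manifold is always one of the tori $L_\seed$. If so, Theorem~\ref{thm_A} would give a particularly simple cluster chart of Rietsch's mirror in types B and D.

Sections~\ref{sec_convex} and~\ref{sec_counting} use little of the group $G$ in constructing the tori $L_\seed$ and proving Proposition~\ref{prop_mutation}. What they need is an anticanonical divisor whose complement has seeds satisfying (S1)--(S3). Representation theory enters when the pole conditions are solved. It would be interesting to carry out this last step for other Fano compactifications of cluster varieties, where the expected answer is a sum of theta functions \cite{GHKK}.

\end{document}
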